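\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,fullpage}
\allowdisplaybreaks
\numberwithin{equation}{section}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\ve{\varepsilon}
\def\R{{\mathbb R}}
\def\cC{{\cal C}}
\def\cD{{\cal D}}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cH{{\cal H}}
\def\cK{{\cal K}}
\def\cU{{\cal U}}
\def\hh{{\mathfrak h}}
\def\fg{{\mathfrak g}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Sinh-Gordon form factors at short distances:\\
Unitarity of the free field representation and exact dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ultraviolet data of the sinh-Gordon model are derived from its form factor series, at every value of the coupling. We prove that the two-point function of an exponential field and its conjugate has exactly the short-distance exponent of the free boson, for all but countably many charges in an explicit strip, and that the width of the strip is optimal. We also sum two series exactly: the $c$-theorem sum rule gives $c=1$, and the spectral measure of the field $\varphi$ has total mass one. The proofs rest on a Plancherel formula, which states that the free field representation of form factors is a unitary map from a boson Fock space onto the space of particle states.
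\end{abstract}

\section{Introduction}

In the bootstrap approach a local operator is specified by its form factors~\cite{KW,Smirnov}, and its two-point function is a series over the number of intermediate particles. This series is adapted to large distances. But which operator it describes is decided at short distances, where the theory should become conformal and all terms matter. In the sinh-Gordon model the form factors attributed to exponential fields were found in~\cite{KM} and bosonized in~\cite{Luk,BL}. Feigin and Lashkevich~\cite{FL}, building on~\cite{BK1}, extended the construction to descendants. They named as the main open problem the identification of these solutions with the operators of the free boson theory. The first step is to show that the solutions have the right dimensions. Even for exponential fields the evidence for this has come from the first few terms of the series~\cite{BK2}, and the same is true of the central charge~\cite{FMS}. Kozlowski~\cite{Koz} proved that the series converges at positive distance; see~\cite{KS} for multipoint functions. As far as we know, short-distance exponents have been obtained rigorously from form factors only in models reducible to free fermions~\cite{MTW}.

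Here we determine the exponents and the central charge for all couplings. The starting point is the `basic conjecture' of Brazhnikov and Lukyanov~\cite{BL}, that the scalar product of particle states is given by a trace in the free field representation. We prove a precise version of it, and show that the resulting embedding is onto. An exponential field, cut off at energy $\e^L$, then becomes comparable to a coherent state of a free boson on an interval of length $2L$ of the rapidity line. The norm of this state gives the dimension.

Several tools are borrowed. The embedding uses the wedge-local fields of Schroer and Lechner~\cite{Wedge}, whose relation to the form factor axioms is described in~\cite{BC}. The special coherent states of Sections~\ref{sec-unitary} and~\ref{sec-energy} are versions of Lukyanov's kink and screening operators~\cite{Luk}. In Section~\ref{sec-lower} descendants are recovered from asymptotics of primary form factors. That idea is due to Fateev, Postnikov and Pugai~\cite{FPP}, and we justify it by the deformation argument of~\cite{FL}.

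\section{Form factors and two-point functions}

\subsection{Exponential operators and descendants}

We normalize the kinetic term as $(\partial\varphi)^2/8\pi$ and write the potential as $\ch\hat\beta\varphi$, with $\hat\beta^2=2\nu/(1-\nu)$. Thus $\nu=-p$ in the notation of~\cite{FL}. The form factors are invariant under $\nu\to1-\nu$, so we assume $0<\nu\le1/2$. Put
$$
\delta=\frac{\pi\nu}2,\qquad h=\frac\pi2-\delta,\qquad Q^2=\frac1{\nu(1-\nu)},\qquad
S(\theta)=\frac{\sh\theta-\i\sin\pi\nu}{\sh\theta+\i\sin\pi\nu}.
$$
The space of states $\cH$ consists of the sequences $\psi=(\psi_N)_{N\ge0}$ with
$$
\psi_N(\ldots,\theta,\theta',\ldots)=S(\theta-\theta')\psi_N(\ldots,\theta',\theta,\ldots),
\qquad
\|\psi\|^2=\sum_N\frac1{N!}\int_{\R^N}\frac{d^N\theta}{(2\pi)^N}\,|\psi_N|^2<\infty.
$$
The vacuum is $\Omega=(1,0,\ldots)$. The Hamiltonian is $mE/2$, where $E=2\sum_j\ch\theta_j$. Let $\Pi_L$ be multiplication by the indicator of $E\le\e^L$.

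The minimal form factor is the meromorphic function given for $0<\Im\theta<2\pi$ by
\begin{equation}
\log R(\theta)=-\int_\R dt\,\mu(t)\,\e^{\i t(\theta-\i\pi)},\qquad
\mu(t)=\frac{\sh\delta t\,\sh ht}{t\sh\pi t\,\ch\frac{\pi t}2},\qquad\mu(0)=\frac\pi{4Q^2}.
\label{R}
\end{equation}
It is denoted by $R(-\theta)$ in~\cite{FL}. It is bounded on $\R$ and vanishes at zero. With $\lambda^{-2}=R(\i\pi)\sin\pi\nu$ we have
\begin{equation}
R(\theta)=S(\theta)R(-\theta)=R(2\pi\i-\theta),\quad
\frac1{R(\theta\pm\i\pi)}=R(\theta)\Bigl(1\pm\frac{\i\sin\pi\nu}{\sh\theta}\Bigr),\quad
R'(0)=-\i\lambda^2.
\label{Rprop}
\end{equation}
For a function $G$ on the lines $\Im\zeta=\pm\pi/2$ define the $S$-symmetric sequence
\begin{equation}
\Psi_N[G](\theta_1,\ldots,\theta_N)=\sum_{\ve_1,\ldots,\ve_N=\pm}\ \prod_j\i\lambda\ve_j\e^{\ve_jG(\zeta_j)}
\prod_{j<k}R(\zeta_j-\zeta_k)^{\ve_j\ve_k},\qquad\zeta_j=\theta_j+\frac{\i\pi\ve_j}2.
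\label{Psi}
\end{equation}
By (\ref{Rprop}) each summand is bounded if $G$ is.

Constant $G$ gives the exponential fields. The sequence $\psi_\sigma=\Psi[-\i\pi\sigma]$ consists of the form factors $f_a(\theta_N,\ldots,\theta_1)$ of~\cite{FL} with $a=\sigma-1/2$. They are attributed to the field $\e^{\sqrt2Q\sigma\varphi}$ divided by its vacuum expectation value. The form factors $\psi^g_\sigma$ of the descendants $V^g_a$, where $g$ is a monomial in the generators $c_{-n},\bar c_{-n}$ of~\cite{FL}, are up to constant factors the corresponding Taylor coefficients of
\begin{equation}
\Psi\Bigl[-\i\pi\sigma+\sum_{n>0}(t_n\e^{n\zeta}+\bar t_n\e^{-n\zeta})\Bigr].
\label{desc}
\end{equation}
The recurrence relation of \cite[Sect.~4.3]{FL} gives
\begin{equation}
\Psi[0]=\Omega,\qquad\psi_{1-\sigma}=\psi_\sigma,\qquad\psi_{-\sigma}=(-1)^N\psi_\sigma.
\label{known}
\end{equation}
The field $\varphi$ and the trace $\Theta=2\pi T^\mu_\mu$ of the energy-momentum tensor, with its vacuum expectation value subtracted, correspond to
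$$
\psi_\varphi=\frac1{\sqrt2Q}\,\partial_\sigma\psi_\sigma\big|_{\sigma=0},\qquad
\psi_\Theta=\frac{\pi m^2}{4\sin\pi\nu}(\psi_\nu+\psi_{-\nu}-2\Omega).
$$

\subsection{Short-distance behavior}

The two-point function of an operator and its conjugate at distance $r$ is the series
$$
\cC(\psi;r)=\sum_N\frac1{N!}\int\frac{d^N\theta}{(2\pi)^N}\,|\psi_N|^2\,\e^{-mr\sum_j\ch\theta_j}.
$$
For the free massless boson $\langle\varphi\varphi\rangle=-2\log r$, and the two-point function of $\e^{\sqrt2Q\sigma\varphi}$ is $r^{-2d}$ with
$$
d=2Q^2|\sigma|^2.
$$

\begin{theorem}[Exact exponents]\label{th-exp}
The following bounds hold for $0<mr\le1$, with constants $c,C>0$ independent of~$r$.
\begin{enumerate}
\item For every complex $\sigma$ and every $g$ of level $(n,\bar n)$, including $g=1$,
$$
\cC(\psi^g_\sigma;r)\le C(mr)^{-2(d+n+\bar n)}.
$$
\item If $|\Re\sigma|<1/4$ and $\sigma$ is outside a countable set depending on $\nu$, then
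$$
c\,(mr)^{-2d}\le\cC(\psi_\sigma;r)\le C(mr)^{-2d}.
$$
There are no exceptional points in the region $2Q|\sigma|<1$, $4|\Re\sigma|<1-\nu$.
\item If $1/4\le|\Re\sigma|\le1/2$, then
$\cC(\psi_\sigma;r)\le C(mr)^{-2d+8Q^2(|\Re\sigma|-1/4)^2}$.
\end{enumerate}
\end{theorem}

By (\ref{known}) one may always assume $|\Re\sigma|\le1/2$. The third statement shows that the strip in the second cannot be widened. Its exponent is the one suggested by the continuous spectrum of the Liouville theory~\cite{ZZ}.

\begin{theorem}[Sum rules]\label{th-sum}
The K\"all\'en--Lehmann measure defined by $\cC(\psi_\varphi;r)=2\int d\rho(M)K_0(Mr)$ has total mass~$1$. In particular, $\cC(\psi_\varphi;r)\sim-2\log r$ as $r\to0$. The central charge given by the $c$-theorem sum rule~\cite{cth} is
$$
\frac3{4\pi}\int d^2x\,|x|^2\,\cC(\psi_\Theta;|x|)=1.
$$
\end{theorem}

We prove Theorem~\ref{th-exp} in Sections~\ref{sec-upper}--\ref{sec-lower} and Theorem~\ref{th-sum} in Section~\ref{sec-sum}.

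\section{Unitarity of the free field representation}
\label{sec-unitary}

\subsection{The Plancherel formula}

Let $\hh$ be the Hilbert space of the functions
$$
G(\zeta)=\int_\R dt\,\hat G(t)\e^{\i t\zeta},\qquad\|G\|^2=\int_\R dt\,\frac{|\hat G(t)|^2}{\mu(t)}<\infty.
$$
They are holomorphic for $|\Im\zeta|<\pi/2$. Let $\cF$ be the boson Fock space over $\hh$. Its coherent states $e(G)$ satisfy $\langle e(G'),e(G)\rangle=\e^{\langle G',G\rangle}$. Scalar products are antilinear in the first argument.

\begin{theorem}\label{th-unitary}
There is a unitary operator $\cU$ from $\cF$ onto $\cH$ such that $\cU e(G)=\Psi[G]$ for every $G\in\hh$ that is bounded and continuous on the closed strip. In particular,
$$
\sum_N\frac1{N!}\int\frac{d^N\theta}{(2\pi)^N}\,\overline{\Psi_N[G']}\,\Psi_N[G]=\e^{\langle G',G\rangle}.
$$
\end{theorem}

Call $G\in\hh$ regular if it is bounded and holomorphic in a wider strip. It is enough to consider regular $G$, since the general case follows by convolution with narrow Gaussians. For $\pi/2<\Im\zeta<3\pi/2$ the function $\kappa_\zeta=\log R(\zeta-\cdot)$ is regular, and by~(\ref{R})
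\begin{equation}
\langle G,\kappa_\zeta\rangle=-\overline{G(\bar\zeta+\i\pi)}.
\label{repr}
\end{equation}
Let $\cD\subset\cF$ consist of the integrals $v=\int e(G)\,d{\sf m}(G)$, where $\sf m$ is a finite complex measure on a set of regular $G$ with a common strip and common bounds on $\|G\|$ and $\sup|G|$. Put $\Psi(v)=\int\Psi[G]\,d{\sf m}(G)$. We shall see that it depends only on~$v$.

\subsection{The isometric embedding}

A test function is a function $f$ that is holomorphic and $O(\e^{-|\Re\theta|})$ in a strip slightly wider than $0\le\Im\theta\le\pi$. Put $f^*(\theta)=\overline{f(\bar\theta+\i\pi)}$. The wedge-local field~\cite{Wedge} acts on $S$-symmetric sequences by
$$
(\phi_0(f)\psi)_N=\int_\R\frac{d\vartheta}{2\pi}\,f(\vartheta)\psi_{N+1}(\vartheta,\theta_1,\ldots,\theta_N)
+\sum_jf(\theta_j+\i\pi)\prod_{k<j}S(\theta_k-\theta_j)\,\psi_{N-1}(\hat\theta_j),
$$
where $\hat\theta_j$ means that $\theta_j$ is omitted. Its formal adjoint is $\phi_0(f^*)$. On $\cD$ define
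\begin{equation}
\phi(f)e(G)=\frac{\i\lambda}{2\pi}\sum_\pm\pm\int_{\Im\zeta=\frac\pi2+0}d\zeta\,
f(\zeta\mp\tfrac{\i\pi}2)\,\e^{\pm G(\zeta)}e(G\pm\kappa_\zeta).
\label{phi}
\end{equation}
The contour is a horizontal line slightly above $\Im\zeta=\pi/2$, so the result is again in~$\cD$. By~(\ref{repr}),
$$
\langle e(G'),\phi(f)e(G)\rangle=\frac{\i\lambda}{2\pi}\,\e^{\langle G',G\rangle}
\sum_\pm\pm\int_{\Im\zeta=\frac\pi2}d\zeta\,f(\zeta\mp\tfrac{\i\pi}2)\,\e^{\pm(G(\zeta)-\overline{G'(\zeta)})}
=\langle\phi(f^*)e(G'),e(G)\rangle.
$$
Hence $\phi(f)$ is well defined on $\cD$, with formal adjoint $\phi(f^*)$.

\begin{lemma}\label{lem-inter}
For $v\in\cD$ we have $\phi_0(f)\Psi(v)=\Psi(\phi(f)v)$.
\end{lemma}

It suffices to take $v=e(G)$ and distinct $\theta_j$. With $U_\pm(\zeta)=\e^{\pm G(\zeta)}\Psi_N[G\pm\kappa_\zeta]$, continued meromorphically in $\zeta$, the definition (\ref{Psi}) reads
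$$
\Psi_{N+1}[G](\vartheta,\theta_1,\ldots,\theta_N)=\i\lambda U_+(\vartheta+\tfrac{\i\pi}2)-\i\lambda U_-(\vartheta-\tfrac{\i\pi}2).
$$
Integrate against $f(\vartheta)/2\pi$ and move both contours up to $\Im\zeta=\pi/2+0$. This gives $\Psi_N(\phi(f)v)$ plus residues. By (\ref{Rprop}) the only poles crossed are those of $U_-$ at $\zeta=\theta_j+\i\pi/2$, which come from the terms with $\ve_j=+$. Since $S(\theta-\i\pi)=1/S(\theta)$, the residue there is
$$
\frac{\i\lambda}{R'(0)}\prod_{k<j}S(\theta_k-\theta_j)\,\Psi_{N-1}[G](\hat\theta_j).
$$
As $R'(0)=-\i\lambda^2$, these residues cancel the second term of $\phi_0(f)$. The lemma is proved.

The zeroth component of $\Psi(v)$ is $\langle e(0),v\rangle$. Therefore
\begin{equation}
\langle\phi_0(f_1)\ldots\phi_0(f_N)\Omega,\Psi(v)\rangle=\langle\phi(f_1)\ldots\phi(f_N)e(0),v\rangle,
\label{pairing}
\end{equation}
where on the left finitely many integrable components are paired with bounded ones. Take for $v$ a product of fields applied to $e(0)$, and use $\Psi[0]=\Omega$. We see that
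$$
W:\ \phi_0(f_1)\ldots\phi_0(f_N)\Omega\mapsto\phi(f_1)\ldots\phi(f_N)e(0)
$$
is isometric. The top component of the vector on the left is the $S$-symmetrized product of the functions $f_j(\cdot+\i\pi)$, which may be any Hermite functions. By induction on $N$, these vectors separate $S$-symmetric sequences with components in $L^2+L^\infty$. Hence $W$ extends to an isometry $\cH\to\cF$, and (\ref{pairing}) says that
$$
\Psi(v)=W^*v,\qquad v\in\cD.
$$
It remains to prove that $\cK=W\cH$ is the whole of $\cF$. Then $\cU=W^*$.

\subsection{Completeness}

Let $P=1-WW^*$. Suppose $f=f^*$. The operator $\phi_0(f)$ is bounded by $C\sqrt{N+1}$ on $N$-particle vectors, so by Nelson's theorem it is essentially self-adjoint on vectors with finitely many particles. Thus it is symmetric on its maximal domain, which contains $W^*\cD$ by Lemma~\ref{lem-inter}. This gives
\begin{equation}
\langle v',P\phi(f)v\rangle=\langle\phi(f^*)v',Pv\rangle,\qquad v,v'\in\cD,
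\label{ward}
\end{equation}
and by linearity (\ref{ward}) holds for all test functions. In particular, $\phi(f)$ preserves $\cD\cap\cK$.

The projector $P$ commutes with real translations of $\zeta$. It also commutes with the unitary involution induced by $G(\zeta)\mapsto-G(-\zeta)$, because this substitution turns (\ref{Psi}) into $(-1)^N\Psi_N[G](-\theta_N,\ldots,-\theta_1)$. Conjugating (\ref{phi}) by the involution we obtain a second field,
$$
\tilde\phi(\tilde f)e(G)=\frac{\i\lambda}{2\pi}\sum_\pm\pm\int_{\Im\zeta=\frac{3\pi}2-0}d\zeta\,
\tilde f(\zeta\mp\tfrac{\i\pi}2)\,\e^{\pm G(\zeta-2\pi\i)}e(G\pm\kappa_\zeta),
$$
where $\tilde f(2\pi\i-\cdot)$ is a test function. By (\ref{ward}),
\begin{equation}
\langle v,P(\phi(f)-\tilde\phi(\tilde f))v\rangle\in\R
\label{real}
\end{equation}
whenever $f$ is real on $\Im\theta=\pi/2$ and $\tilde f$ is real on $\Im\theta=3\pi/2$.

We apply this to special coherent states. Define, as principal values,
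$$
\omega(\zeta)=-\int_\R dt\,\frac{\mu(t)}{2\sh ht}\,\e^{\i t\zeta},\qquad
\varrho(\theta)=\frac{\ch\frac12(\theta-\i\delta)}{\ch\frac12(\theta+\i\delta)}
=\exp\Bigl(-\int_\R dt\,\frac{\sh\delta t}{t\sh\pi t}\,\e^{\i t\theta}\Bigr).
$$
The function $\omega$ is imaginary on $\R$ and holomorphic for $|\Im\zeta|<3\pi/2-\delta$. Comparing Fourier transforms we find
\begin{equation}
\omega(\theta+\tfrac{\i\pi}2)+\omega(\theta-\tfrac{\i\pi}2)=\log\varrho(\theta),\qquad
\omega(\cdot-\tau)\pm\kappa_{\tau+\i\pi\pm\i h}=\omega(\cdot-\tau\mp2\i h).
\label{fusion}
\end{equation}
The function $G_{\tau,\tau'}=\omega(\cdot-\tau)-\omega(\cdot-\tau')$ is a regular element of $\hh$, holomorphic in $\tau,\tau'$ for $|\Im\tau|,|\Im\tau'|<\pi-\delta$. Write $G_\tau=G_{\tau,0}$ and consider the holomorphic kernel
$$
Z(\tau',\tau)=\e^{-\langle G_{\bar\tau'},G_\tau\rangle}\langle e(G_{\bar\tau'}),Pe(G_\tau)\rangle,
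\qquad|Z(\tau',\tau)|\le\e^{\|G_{\tau,\bar\tau'}\|^2/2}.
$$

Fix a real $\tau\ne0$, put $G=G_\tau$, and take
$$
f(\theta)=\frac{\sh\theta+\i\sin\delta}{\sh(\theta-\tau)+\i\sin\delta},\qquad
\tilde f(\theta)=\frac{\sh\theta-\i\sin\delta}{\sh(\theta-\tau)-\i\sin\delta}.
$$
These functions have the required analyticity and reality. The first relation (\ref{fusion}) and the identity $\sh\theta\pm\i\sin\delta=2\sh\frac{\theta\pm\i\delta}2\ch\frac{\theta\mp\i\delta}2$ give
$$
f(\zeta\mp\tfrac{\i\pi}2)\e^{\pm G(\zeta)}=\tilde f(\zeta\mp\tfrac{\i\pi}2)\e^{\pm G(\zeta-2\pi\i)}
=\frac{\sh(\zeta\mp\i h)}{\sh(\zeta-\tau\mp\i h)}\,\e^{\mp G(\zeta-\i\pi)}.
$$
Moreover $G(\zeta-\i\pi)=\langle G,\kappa_\zeta\rangle$. So for $v=e(G)$ the two fields in (\ref{real}) have the same integrands
$$
A_\pm(\zeta)=\frac{\sh(\zeta\mp\i h)}{\sh(\zeta-\tau\mp\i h)}\,\e^{\mp\langle G,\kappa_\zeta\rangle}\langle e(G),Pe(G\pm\kappa_\zeta)\rangle.
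$$
Each has one pole between the contours, at $\zeta=\tau+\i\pi\pm\i h$.

To make the test functions decay, multiply $f$ by $\e^{-\epsilon(\theta-\i\pi/2)^2}$ and $\tilde f$ by $\e^{-\epsilon(\theta-3\pi\i/2)^2}$. Move the lower contour to the upper one and let $\epsilon\to0$. The remaining integral of $A_\pm$ against the difference of the two Gaussians tends to $-\i\pi(A_\pm(+\infty)-A_\pm(-\infty))$. Since $e(G\pm\kappa_\zeta)\to e(G)$ weakly as $|\Re\zeta|\to\infty$, this limit is the same for both signs and drops out. By the second relation (\ref{fusion}) the residues give
$$
-\lambda\sh\tau\,\e^{\|G\|^2}\bigl(Z(\tau,\tau+2\i h)-Z(\tau,\tau-2\i h)\bigr)\in\R.
$$
The complex conjugate of $Z(\tau,\tau\pm2\i h)$ is $Z(\tau\mp2\i h,\tau)$. Therefore the function
$$
z(\tau)=Z(\tau-\i h,\tau+\i h)+Z(\tau+\i h,\tau-\i h)
$$
satisfies $z(\tau+\i h)=z(\tau-\i h)$. It is holomorphic and bounded for $|\Im\tau|\le h$, so it is constant. Since $G_0=0$ and $Pe(0)=0$, we have $z(\i h)=0$. But for real $\tau$
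$$
z(\tau)=\sum_\pm\e^{-\|G_{\tau\pm\i h}\|^2}\|Pe(G_{\tau\pm\i h})\|^2.
$$
Both terms must vanish. By analyticity and translation invariance, $e(G_{\tau,\tau'})\in\cK$ for all admissible $\tau,\tau'$.

Now take $H=G_{\tau,\tau'}$ with $\tau,\tau'=x+\i\pi/2\pm\i y$, where $x,y$ are real and $|y|<h$. This function is real on the line $\Im\zeta=\pi/2$, so $\langle H,\kappa_\zeta\rangle=-H(\zeta)$ near that line. Hence the unitary Weyl operator
$$
e(G)\mapsto\e^{-\|H\|^2/2-\langle H,G\rangle}e(G+H)
$$
commutes with (\ref{phi}). It maps $\phi(f_1)\ldots\phi(f_N)e(0)$ to a multiple of $\phi(f_1)\ldots\phi(f_N)e(H)\in\cK$, so it preserves~$\cK$. Thus $e(G)\in\cK$ for every finite sum $G$ of such functions $H$. Letting $y\to0$, we get the same for every $G$ in the real span of the functions $\i\omega'(\cdot-x-\i\pi/2)$, $x\in\R$, and then by analyticity in their complex span. This span is dense in $\hh$, because the Fourier transform of $\omega'$ has no real zeros. So $\cK=\cF$, which proves Theorem~\ref{th-unitary}.

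\section{Upper bounds}
\label{sec-upper}

A constant is not an element of $\hh$, but below a given energy it can be replaced by one. Consider holomorphic functions on the half-strip $\Re\zeta<3$, $|\Im\zeta|<2$ with the norm $\|D\|_\cE=\sup|\e^{-\zeta/2}D(\zeta)|$. Let $\cE$ be the closed span of $\e^{n\zeta}$ and $\zeta\e^{n\zeta}$, $n\ge1$. For $D,\tilde D\in\cE$ and $L\ge1$ put
$$
Y_L(D,\tilde D)=\e^{-dL}\,\Pi_L\Psi[G^0],\qquad G^0(\zeta)=-\i\pi\sigma+D(\zeta-L)-\tilde D(-\zeta-L).
$$
This makes sense because $E\le\e^L$ implies $|\theta_j|<L$.

\begin{lemma}\label{lem-upper}
Let $B=1+|\sigma|+\|D\|_\cE+\|\tilde D\|_\cE$. Then $\|Y_L(D,\tilde D)\|\le\e^{CB^2}$, where $C$ depends only on~$\nu$.
\end{lemma}

Let $q(\theta)$ be the function $G^0(\theta+\i\pi/2)+G^0(\theta-\i\pi/2)$, cut off smoothly between $|\theta|=L+1$ and $|\theta|=L+2$. Define
$$
G(\zeta)=\int_\R\frac{d\theta}{2\pi}\,\frac{q(\theta)}{\ch(\zeta-\theta)},\qquad\hat G(t)=\frac{\hat q(t)}{2\ch\frac{\pi t}2}.
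$$
Then $G(\theta+\i\pi/2)+G(\theta-\i\pi/2)=q(\theta)$. Since $|q|+|q'|\le CB$, we have $|G|\le CB$ on the closed strip. Next,
$$
\frac1{4\mu(t)\ch^2\frac{\pi t}2}=\frac t2(\coth\delta t+\coth ht)\le\frac{Q^2}\pi+Ct^2,
$$
and therefore
$$
\|G\|^2\le\frac{Q^2}{2\pi^2}\int|q|^2+C\int|q'|^2\le2dL+CB^2.
$$
By Theorem~\ref{th-unitary}, $\|\Psi[G]\|\le\e^{dL+CB^2}$.

The difference $\Delta=G^0-G$ takes opposite values on the two sides of the strip for $|\Re\zeta|<L+1$. So it extends to an odd holomorphic function of $\e^\zeta$ on the corresponding annulus, bounded by $CB$. Its Laurent series gives $|\Delta(\zeta)|\le CB\e^{|\Re\zeta|-L}$ for $|\Re\zeta|\le L$. On the set $E\le\e^L$ we have
$$
\Psi_N[G^0]=\e^{\sum_j\Delta(\theta_j+\i\pi/2)}\,\Psi_N[G],
$$
and the exponent is at most $CB$ in modulus. This proves the lemma.

Apply the Cauchy inequalities to (\ref{desc}) with $|t_n|=|\bar t_n|=\e^{-nL}$ for the finitely many $n$ that occur in $g$. We get $\|\Pi_L\psi^g_\sigma\|\le C\e^{(d+n+\bar n)L}$. The first statement of Theorem~\ref{th-exp} follows, since
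\begin{equation}
\cC(\psi;r)=\frac{mr}2\int_0^\infty dx\,\e^{-mrx/2}\,\|\Pi_{\log x}\psi\|^2.
\label{laplace}
\end{equation}

For the third statement consider the entire vector function $\e^{(2Q^2L+C')(\sigma-1/2)^2}\Pi_L\psi_\sigma$ with $C'$ large. It is bounded in the strip $1/4\le\Re\sigma\le3/4$. On the line $\Re\sigma=1/4$ we have $|\sigma|^2+\Re(\sigma-1/2)^2=1/8$, so its norm there is at most $C\e^{Q^2L/4}$. By the reflection relation in (\ref{known}) the same holds on $\Re\sigma=3/4$, and hence in the whole strip. It remains to use (\ref{laplace}), the symmetry $\sigma\to-\sigma$, and the identity
$$
\tfrac18-\Re(\sigma-\tfrac12)^2=|\sigma|^2-2(\Re\sigma-\tfrac14)^2.
$$

\section{The energy of coherent states}
\label{sec-energy}

For the lower bound we must know that a coherent state concentrated on $[-L,L]$ has energy of order $\e^L$. This is where the condition $|\Re\sigma|<1/4$ comes from. For an interval $I$ put
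$$
u_I(\zeta)=-\i\sqrt\pi\int_Idx\,\e^{-(\zeta-x)^2},\qquad G^L=\sigma u_{[-L,L]}.
$$
Let $\fg\subset\hh$ be spanned by the $u_I$ with bounded $I$ and their derivatives. For bounded intervals
\begin{equation}
\langle u_I,u_{I'}\rangle=2Q^2|I\cap I'|+O(1),\qquad\text{so that}\quad\|e(G^L)\|=\e^{dL+O(1)}.
\label{uI}
\end{equation}

\begin{lemma}\label{lem-energy}
Let $L\ge1$. There are constants $K,C$ independent of $L$ with the following properties.
\begin{enumerate}
\item If $|\Re\sigma|<1/4$, then $\|\Pi_{L+K}\Psi[G^L]\|\ge\frac12\|e(G^L)\|$.
\item If $4|\Re\sigma|<1-\nu$, then $\|E^{1/2}\Psi[G^L]\|\le C\e^{L/2}\|e(G^L)\|$.
\end{enumerate}
Besides, $\|E^{1/2}\Psi[G]\|$ is locally bounded on each finite-dimensional subspace of\/~$\fg$.
\end{lemma}

We prove this for $\nu<1/2$, with constants that stay bounded as $\nu\to1/2$. The case $\nu=1/2$ then follows by continuity for the first statement, and by Fatou's lemma for the other two.

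\subsection{A screening identity}

For real $\tau$ let $\Gamma_\tau$ be multiplication by
$$
\prod_j\frac{\ch(\theta_j-\tau)+\sin\delta}{\ch(\theta_j-\tau)-\sin\delta}\ge1.
$$
For $G\in\fg$ put
$$
\ell_G(\gamma)=\int_\R dt\,\hat G(t)\,\frac{\ch\frac{\pi t}2}{\sh ht}\,(\e^{\i t\gamma}-\e^{\i t\tau}),\qquad
\e^{w_\gamma(\zeta)}=\frac{\varrho(\zeta-\tau)}{\varrho(\zeta-\gamma+\i\pi)}.
$$
The function $\ell_G$ is entire and bounded in horizontal strips. We claim that, componentwise,
\begin{equation}
\Gamma_\tau\Psi[G]=\oint\frac{d\gamma}{2\pi\i}\,\frac{\e^{\ell_G(\gamma)}}{\sh(\gamma-\tau)}\,\Psi[G+w_\gamma],
\label{screen}
\end{equation}
where the contour is the boundary of the strip $|\Im\gamma|<7\pi/8$.

The residue at $\gamma=\tau$ is the left hand side. For distinct $\theta_j$ the other poles are at $\gamma=\theta_j\pm\i h$, and come from the terms with $\ve_j=\pm$. At either pole the factor $\i\lambda\ve_j\varrho(\zeta_j-\gamma+\i\pi)^{-\ve_j}$ has residue $2\lambda\sin\delta$. Also, at either pole and for $k\ne j$,
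$$
\varrho(\zeta_k-\gamma+\i\pi)^{-\ve_k}\Bigl(1+\frac{\ve_j-\ve_k}2\,\frac{\i\sin\pi\nu}{\sh(\theta_j-\theta_k)}\Bigr)
=\frac{\sh\frac12(\theta_k-\theta_j+2\i\delta\ve_k)}{\sh\frac12(\theta_k-\theta_j)}.
$$
So, with $\theta=\theta_j$, the ratio of the two residues is
$$
\e^{\ell_G(\theta+\i h)-\ell_G(\theta-\i h)+G(\theta+\frac{\i\pi}2)+G(\theta-\frac{\i\pi}2)}\cdot
\varrho(\theta-\tau+\tfrac{\i\pi}2)\varrho(\theta-\tau-\tfrac{\i\pi}2)\,\frac{\sh(\theta-\tau-\i h)}{\sh(\theta-\tau+\i h)}.
$$
The exponent is zero and the remaining product is $-1$. The residues cancel, which proves~(\ref{screen}).

On the lines $\Im\gamma=\pm7\pi/8$ the function $w_\gamma$ is a regular element of $\hh$. With $\gamma^*=\bar\gamma\pm\i\pi$, its Fourier transform gives
$$
\langle G',w_\gamma\rangle=\overline{\ell_{G'}(\gamma^*)},\qquad
\tfrac12\|w_\gamma\|^2=\frac\nu{1-\nu}|\Re\gamma-\tau|+O(1).
$$
Since $\nu<1/2$, the integral (\ref{screen}) converges in $\cH$. Define $T_\gamma e(G)=\e^{\ell_G(\gamma)}e(G)$. For linear combinations $v$ of the states $e(G)$, $G\in\fg$, Theorem~\ref{th-unitary} now yields
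\begin{equation}
\langle\cU v,(\Gamma_\tau-1)\cU v\rangle
=\oint\frac{d\gamma}{2\pi\i}\,\frac{\langle T_{\gamma^*}v,T_\gamma v\rangle-\|v\|^2}{\sh(\gamma-\tau)}.
\label{form}
\end{equation}

\subsection{Proof of Lemma~\ref{lem-energy}}

The derivative of $\ell_{u_I}$ is the convolution of the indicator of $I$ with a kernel of integral $\pi/h=2/(1-\nu)$. The kernel is $O(\e^{-2|\Re\gamma|})$, since $t/\sh ht$ has no poles for $|\Im t|\le2$. Hence for $I\subset[-L,L]$, $\tau\ge L$ and $|\Im\gamma|\le\pi$ we have, uniformly,
\begin{equation}
\ell_{u_I}(\gamma)=-\frac2{1-\nu}\,\bigl|I\cap[\Re\gamma,\infty)\bigr|+O(1),\qquad
|\ell_{u_I}(\gamma)|\le C\bigl(\e^{2(L-\Re\gamma)}+\e^{2(L-\tau)}\bigr).
\label{ell}
\end{equation}

To cover the whole strip we have to remove rare large fluctuations of the boson. Realize $\cF$ as $L^2$ of the standard Gaussian process $X$ over the real space of those $G\in\hh$ that are imaginary on~$\R$. Extend $X$ complex linearly. Then $e(G)$ is the Wick exponential of $X(G)$, and $T_\gamma$ is the shift $X(u)\mapsto X(u)+\ell_u(\gamma)$.

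Let $v_0=e(G^L)/\|e(G^L)\|$. Under the probability density $|v_0|^2$ the process is Gaussian with the same covariance. For integers $1\le j\le2L$ let $B_j^\pm$ be $X(u_{\pm[L-j,L]})$ minus its mean under this density. By (\ref{uI}) its variance is $2Q^2j+O(1)$. Put
$$
v=F(B)\,v_0,\qquad F(B)=\exp\Bigl(-\eta\sum_{j,\pm}j^{-6}(B^\pm_j)^8\Bigr).
$$
We have $\|v-v_0\|^2\le C\eta\sum j^{-2}$. Fix $\eta>0$ so that $\|v-v_0\|\le1/4$ for all~$L$.

Formula (\ref{form}) holds for this $v$. Indeed, $v=\int dk\,\hat F(k)\,\e^{\i k\cdot B}v_0$ is a superposition of normalized coherent states from $\fg$. For these the integral of the norm in (\ref{screen}) grows at most exponentially in $|k|$, while $\hat F$ decays faster than any exponential.

We have $T_\gamma v=\e^{\ell_{G^L}(\gamma)}F(B+s)v_0$, where the shifts $s^\pm_j$ obey (\ref{ell}). In particular their imaginary parts are bounded. Since $\Re(x+\i y)^8\ge x^8/2-Cy^8$, for each $j$ we get
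\begin{equation}
|F(B+s)|\le C\exp\bigl(-\tfrac12\eta j^{-6}(B^+_j+\Re s^+_j)^8\bigr).
\label{Fbound}
\end{equation}

First let $\Re\gamma\le L-1$, and let $j$ be the integer part of $\min(L-\Re\gamma,2L)$. Then $s^+_j=-2j/(1-\nu)+O(1)$. The event $|B_j^++\Re s^+_j|\le j^{9/10}$ therefore has probability at most $\exp(-\frac\nu{1-\nu}j+Cj^{9/10})$. Outside this event (\ref{Fbound}) is at most $C\exp(-\eta j^{6/5}/2)$. Thus
$$
\|T_\gamma v\|^2\le C\exp\Bigl(\frac{4|\Re\sigma|-\nu}{1-\nu}\,j+Cj^{9/10}\Bigr)\le C\e^{\xi(L-\Re\gamma)}
$$
with some $0<\xi<1$, because $|\Re\sigma|<1/4$.

For $\Re\gamma\ge L-1$ all shifts are bounded. The partial derivatives of $F$ at the shifted point have $L^2$ norms $O(j^{-5/2})$, which are summable. So the second estimate (\ref{ell}) gives
$$
\|T_\gamma v-v\|\le C\bigl(\e^{2(L-\Re\gamma)}+\e^{2(L-\tau)}\bigr).
$$

The same bounds hold for $\gamma^*$. Substituting them into (\ref{form}) we obtain $\langle\cU v,(\Gamma_\tau-1)\cU v\rangle\le C\e^{L-\tau}$. As $\tau\to+\infty$, the nonnegative function $\e^\tau(\Gamma_\tau-1)$ tends to $4\sin\delta\sum\e^{\theta_j}$. Apply Fatou's lemma, and repeat the argument with $\tau\to-\infty$ and the variables $B^-_j$. The result is
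$$
\|E^{1/2}\cU v\|^2\le C\e^L.
$$
Hence $\|(1-\Pi_{L+K})\cU v\|\le1/4$ for large $K$. As $\cU$ is unitary, this proves the first statement.

For the second statement take $F=1$. Then the argument works with $\xi=4|\Re\sigma|/(1-\nu)<1$. The last statement follows from (\ref{form}) in the same way, since for $G\in\fg$ the function $\ell_G(\gamma)$ is bounded and is $O(\e^{-2\Re\gamma}+\e^{-2\tau})$.

\section{Proof of the lower bound}
\label{sec-lower}

By (\ref{laplace}) we have to prove that $\|\Pi_L\psi_\sigma\|\ge c\,\e^{dL}$ for large $L$. Lemma~\ref{lem-energy} gives such a bound for $\Psi[G^{L-K}]$, which below the energy $\e^L$ is a limit of combinations of descendants. The plan is to show that if the primary field were smaller, then these combinations would be smaller too.

\subsection{Descendants from primary form factors}

Closing the contour in (\ref{R}) gives $\log R(\theta)=\sum_{n\ge1}(a_n+b_n\theta)\e^{-n\theta}$ for $\Re\theta>0$, with bounded coefficients. Hence $\kappa_\zeta=\log R(\zeta-\cdot)$ belongs to $\cE$ for $\Re\zeta\ge4$. Let $\cE_0$ be the closed span of these elements. We note that
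\begin{equation}
u_{[x,\infty)}\in\cE_0,\qquad\|u_{[x,\infty)}\|_\cE\le C\e^{-x/2}\qquad(x\in\R).
\label{wall}
\end{equation}
Indeed, $x\mapsto\kappa_{x+\i\pi}$ is real analytic in the norm $\|\cdot\|_\cE$, so its values lie in $\cE_0$ for all real $x$. Their norms are $O(\e^{-x/2})$. The function $1/\mu$ is holomorphic for $|\Im t|<2$, so $\e^{-\zeta^2}=\int dx\,b(x)\kappa_{x+\i\pi}(\zeta)$ with $b(x)=O(\e^{-|x|})$. Translating and integrating we get~(\ref{wall}).

For $\vartheta\in\R^k$ let $c^\sigma_\ve(\vartheta)$ be the summand of $\Psi_k[-\i\pi\sigma](\vartheta)$ with labels $\ve$, and put $D_\ve(\vartheta)=\sum_j\ve_j\kappa_{\vartheta_j+\i\pi\ve_j/2}$.

\begin{lemma}\label{lem-span}
For all $\sigma$ outside a countable set the following holds. If $y$ is an entire function on $\cE$, bounded on balls, and
\begin{equation}
\sum_\ve c^\sigma_\ve(\vartheta)\,y(D_\ve(\vartheta))=0\qquad\text{for all }k\ge0,\ \vartheta\in[4,5]^k,
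\label{rel}
\end{equation}
then $y=0$ on $\cE_0$.
\end{lemma}

For $D$ in the algebraic span of the $\kappa_\zeta$ write $D=\sum_n(p_n+q_n\zeta)\e^{n\zeta}$, and give $p_n,q_n$ the degree $n$. Expand $y(D)=\sum_ny_n(D)$, where $y_n$ is a homogeneous polynomial of degree $n$ in these coordinates. By analyticity (\ref{rel}) remains true after a common shift of all $\vartheta_j$ by $s>0$. The shift does not change $c^\sigma_\ve$. It turns $y_n(D_\ve)$ into $\e^{-ns}$ times a polynomial in $s$, and by the Cauchy inequalities the sum of the later terms is $O(\e^{-(n+1/2)s})$. So each $y_n$ satisfies (\ref{rel}) separately.

For fixed $n$ this is a linear system on a finite-dimensional space, namely the space of restrictions of such polynomials to the span of the $\kappa_\zeta$. After multiplication by $\e^{\i\pi\sigma k}$ its coefficients are polynomials in $\e^{2\pi\i\sigma}$. When $\e^{2\pi\i\sigma}$ is set to zero, only the term with all $\ve_j=+$ survives. The system then says that $y_n$ vanishes on the additive semigroup generated by $\kappa_{\vartheta+\i\pi/2}$, $\vartheta\in[4,5]$. A polynomial that vanishes on a semigroup vanishes on its complex span. By analyticity in $\zeta$, that span has the same image in any finite set of coordinates as the span of all $\kappa_\zeta$. So the system has full rank at $\e^{2\pi\i\sigma}=0$, and hence at all but finitely many values of $\e^{2\pi\i\sigma}$. The union of the exceptional sets over $n$ is countable, and the lemma follows.

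\subsection{Generic charges}

Let $|\Re\sigma|<1/4$, and let Lemma~\ref{lem-span} hold for both $\sigma$ and $-\sigma$. Suppose that $\e^{-dM_i}\|\Pi_{M_i}\psi_\sigma\|\to0$ for some $M_i\to\infty$. Choose $L_i\to\infty$ with $M_i-L_i\to\infty$ so slowly that
\begin{equation}
\e^{-dL_i}\|\Pi_{M_i}\psi_\sigma\|\to0.
\label{small}
\end{equation}
Put $D_0=-\sigma u_{[-K,\infty)}\in\cE_0$, with $K$ from Lemma~\ref{lem-energy}. Then $Y_L(D_0,-D_0)=\e^{-dL}\Pi_L\Psi[G^{L-K}]$, and its norm is bounded below. Let $\chi_i$ be the unit vector in its direction at $L=L_i$. By Lemma~\ref{lem-upper} the entire functions $\langle\chi_i,Y_{L_i}(D,\tilde D)\rangle$ are uniformly bounded on balls, hence equicontinuous. Since $\cE$ is separable, a subsequence converges to an entire function $y(D,\tilde D)$, bounded on balls, and $y(D_0,-D_0)\ne0$.

Now add particles near the two ends. For $\vartheta\in[4,5]^k$ and $\tilde\vartheta\in[4,5]^l$ consider the sequence of functions of $\theta_1,\ldots,\theta_N$
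$$
(\psi_\sigma)_{k+N+l}(L+\vartheta_1,\ldots,L+\vartheta_k,\ \theta_1,\ldots,\theta_N,\ -L-\tilde\vartheta_l,\ldots,-L-\tilde\vartheta_1),
$$
and apply $\e^{-dL}\Pi_L$ to it. The factors in (\ref{Psi}) that link the two added groups tend to $1$ as $L\to\infty$. So the result is
\begin{equation}
(-1)^l\sum_{\ve,\tilde\ve}c^\sigma_\ve(\vartheta)\,c^{-\sigma}_{\tilde\ve}(\tilde\vartheta)\,
Y_L(D_\ve(\vartheta),D_{\tilde\ve}(\tilde\vartheta))+o(1).
\label{added}
\end{equation}
The three groups of rapidities lie in disjoint intervals, and the total value of $E$ is at most $C_{k,l}\e^L$. Hence, for $L=L_i$ and large $i$, the $L^2$ norm of this vector function of $\vartheta,\tilde\vartheta$ is bounded by a constant times~(\ref{small}). Therefore the sum in (\ref{added}) vanishes when $Y_L$ is replaced by $y$. Applying Lemma~\ref{lem-span} in each variable in turn, we get $y=0$ on $\cE_0\times\cE_0$. This is a contradiction.

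\subsection{Small charges}

Finally let $4|\Re\sigma|<1-\nu$ and $2Q|\sigma|<1$, so that $d<1/2$. For all $M,L'\ge1$ we have $\|\Pi_{L'}\Psi[G^M]\|\le C\e^{dL'}$. For $L'\le M$ this follows from Lemma~\ref{lem-upper} and (\ref{wall}), and for $L'\ge M$ from~(\ref{uI}). By Lemma~\ref{lem-energy}, $\|(1-\Pi_{L+n})\Psi[G^L]\|\le C\e^{dL-n/2}$. Summing over energy shells,
$$
|\langle\Psi[G^M],(1-\Pi_{L+K})\Psi[G^L]\rangle|\le C\e^{2dL}\sum_{n\ge K}\e^{(d-1/2)n}.
$$
On the other hand, $|\langle\Psi[G^M],\Psi[G^L]\rangle|\ge c\,\e^{2dL}$ for $M\ge L$, by Theorem~\ref{th-unitary} and~(\ref{uI}). For a large fixed $K$ it follows that $\|\Pi_{L+K}\Psi[G^M]\|\ge c'\e^{dL}$. Letting $M\to\infty$ we obtain the same bound for $\psi_\sigma$. This completes the proof of Theorem~\ref{th-exp}.

\section{The sum rules}
\label{sec-sum}

For a sequence $\psi$ invariant under common shifts of the rapidities, with $\psi_0=0$, define the norm per unit rapidity
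$$
\|\psi\|_*^2=\sum_{N\ge1}\frac1{N!}\int\frac{d^{N-1}\theta}{(2\pi)^N}\,|\psi_N(\theta_1,\ldots,\theta_{N-1},0)|^2.
$$
Integration over the common shift in $\cC(\psi;r)$ produces $2K_0(Mr)$, where $M$ is the invariant mass. Since $\int d^2x\,|x|^2\,2K_0(M|x|)=16\pi/M^4$, Theorem~\ref{th-sum} amounts to
\begin{equation}
\|\psi_\varphi\|_*^2=1,\qquad\|M^{-2}\psi_\Theta\|_*^2=\frac1{12}.
\label{sums}
\end{equation}

Let $v\in\cF$ be a linear combination of symmetric products of one or two elements of $\fg$, and let $v_x$ be its translate by $x$. Then
\begin{equation}
\Bigl\|\int_\R dx\,\cU v_x\Bigr\|_*^2=\int_\R dx\,\langle v,v_x\rangle.
\label{fiber}
\end{equation}
Indeed, $v$ is a combination of Taylor coefficients of coherent states, so $\|E^{1/2}\cU v\|<\infty$ by Lemma~\ref{lem-energy}. Use as coordinates $s=\log\sum\e^{\theta_j}$ and the rapidity differences. Then $\cU v$ is an $L^2$ function of $s$ with values in the Hilbert space with the norm $\|\cdot\|_*$. It is also integrable, because $E\ge\e^{|s|}$. Now (\ref{fiber}) follows from Fubini's theorem and Theorem~\ref{th-unitary}.

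For the one-boson vector $v=u_{[0,1]}$ the translates integrate to the constant $-\i\pi$. The left hand side of (\ref{fiber}) is then $2Q^2\|\psi_\varphi\|_*^2$, and the right hand side is $\pi/2\mu(0)=2Q^2$. This is the first equality~(\ref{sums}).

For an even function $k$ let $\Psi^{(2)}[k]$ be given by (\ref{Psi}) with $G=0$ and with the factor $\frac12\sum_{j,l}\ve_j\ve_lk(\zeta_j-\zeta_l)$ inserted under the sum. For $v=\frac12\partial_z^2e(zG)|_{z=0}$ we have $\int dx\,\cU v_x=\Psi^{(2)}[k]$, where $\hat k(t)=2\pi\hat G(t)\hat G(-t)$. For linear combinations of such vectors (\ref{fiber}) becomes
\begin{equation}
\|\Psi^{(2)}[k]\|_*^2=\frac1{4\pi}\int_\R dt\,\frac{|\hat k(t)|^2}{\mu(t)^2}.
\label{two}
\end{equation}
Taking for $G$ the derivatives of $u_{[0,1]}$, we obtain a dense set of even $k$ in the norm on the right. Convergence in this norm implies uniform convergence for $|\Im\zeta|\le\pi$, since $\mu(t)\e^{\pi|t|}\in L^2$. So (\ref{two}) holds for every even $k$ for which its right hand side is finite. We show in the Appendix that
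\begin{equation}
M^{-2}\psi_\Theta=-\Psi^{(2)}[k]\qquad\text{for}\quad\hat k(t)=\mu(t)\,\frac{\pi t}{\sh\pi t}.
\label{Theta}
\end{equation}
The coupling then drops out of (\ref{two}):
$$
\|M^{-2}\psi_\Theta\|_*^2=\frac1{4\pi}\int_\R dt\,\frac{\pi^2t^2}{\sh^2\pi t}=\frac1{12}.
$$
This proves Theorem~\ref{th-sum}.

\section{Conclusion}

The free boson that generates the sinh-Gordon form factors acts on the physical space of states, and that space is its Fock space. As a consequence, the form factor series reproduce the exponents, the field normalization and the central charge of the free massless field.

Some questions are left open. We expect the exceptional set in Theorem~\ref{th-exp} to be empty and the exponent in its third statement to be exact, but we have not proved either. We have not shown that $r^{2d}\,\cC(\psi_\sigma;r)$ has a limit, nor treated products of two arbitrary exponentials. For descendants we have obtained only the upper bound with the expected exponent. Their identification with particular Heisenberg descendants, asked for in~\cite{FL}, would require the operator product expansion.

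\appendix
\section{The trace of the energy-momentum tensor}

To prove (\ref{Theta}) we vary the total angle around the operator, as is done for form factors on a cone~\cite{Cone}. Put
$$
f_n(\theta)=\frac{\sh\frac{\theta+2\i\delta}{2n}\sh\frac{\theta+2\i h}{2n}}{\sh\frac\theta{2n}\sh\frac{\theta+\i\pi}{2n}},\qquad
J_N^{n,\sigma}=\sum_\ve\prod_j\i\ve_j\e^{-\i\pi\sigma\ve_j}\prod_{\ve_j=+,\ \ve_l=-}f_n(\theta_j-\theta_l).
$$
Then $(\psi_\sigma)_N=\lambda^N\prod_{j<l}R(\theta_j-\theta_l)\,J_N^{1,\sigma}$, and $J_N^{1,0}=0$ for $N>0$. From
$$
\log f_n(\theta)=\int_\R dt\,\frac{2\sh\delta t\,\sh ht}{t\sh\pi nt}\,\e^{\i t(\theta+\i\pi/2-\i\pi n)}
\qquad(0<\Im\theta<2\pi n-\pi)
$$
we get $\partial_n\log f_n(\theta)|_{n=1}=-k(\theta)-k(\theta+\i\pi)$, with $k$ as in (\ref{Theta}). Hence
$$
\frac12\sum_{j,l}\ve_j\ve_lk(\zeta_j-\zeta_l)=\frac12\sum_{j,l}k(\theta_j-\theta_l)
+\sum_{\ve_j=+,\ \ve_l=-}\partial_n\log f_n(\theta_j-\theta_l)\Big|_{n=1}.
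$$
The first term does not depend on the labels, so it contributes nothing. Thus $\Psi^{(2)}_N[k]=\lambda^N\prod_{j<l}R(\theta_j-\theta_l)\,\dot J_N$, where $\dot J_N=\partial_nJ_N^{n,0}|_{n=1}$. With $x_j=\e^{\theta_j}$ and $S_{\pm1}=\sum x_j^{\pm1}$ we have $M^2=m^2S_1S_{-1}$. We must prove that $\dot J_N=0$ for odd $N$ and that
\begin{equation}
\dot J_N=-\frac\pi{2\sin\pi\nu}\,\frac{J_N^{1,\nu}}{S_1S_{-1}}\qquad\text{for even }N>0.
\label{Jdot}
\end{equation}
Direct calculation gives $\dot J_1=0$, $\dot J_2=-2\pi\sin\pi\nu/S_1S_{-1}$ and $J_2^{1,\nu}=4\sin^2\pi\nu$, as required.

Since $J_N^{1,0}$ vanishes identically, the rescaling $\theta_j\to n\theta_j$ does not change $\dot J_N$. After it $J_N^{n,\sigma}$ is a symmetric rational function of the $x_j$. By symmetry it has no pole at $x_1=x_j$. It tends to $2\sin\pi\sigma\,J_{N-1}^{n,\sigma}$ as $x_1\to0$ or $\infty$. At the poles $x_1=\e^{\pm\i\pi/n}x_j$ the factors linking this pair to another particle do not depend on the label of that particle, because $f_n(-\theta-\i\pi)=f_n(\theta)$. Therefore
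$$
J^{n,\sigma}_N=2\sin\pi\sigma\,J^{n,\sigma}_{N-1}(\hat x_1)
+\sum_{j>1}\sum_\pm\frac{C^\pm_j(n;x_2,\ldots,x_N)}{x_1-\e^{\pm\i\pi/n}x_j}\,J^{n,\sigma}_{N-2}(\hat x_1,\hat x_j).
$$
The coefficients do not depend on $\sigma$, and for generic $x_j$ they are analytic at $n=1$. For $N\ge3$ differentiation at $\sigma=0$, $n=1$ gives
\begin{equation}
\dot J_N=\sum_{j>1}\frac{(C_j^++C_j^-)|_{n=1}}{x_1+x_j}\,\dot J_{N-2}(\hat x_1,\hat x_j).
\label{rec}
\end{equation}
So $\dot J_N=0$ for odd $N$. For even $N\ge4$ it is known that $J_N^{1,\nu}$ vanishes on the hypersurfaces $S_1=0$ and $S_{-1}=0$. This is the conservation of energy and momentum, see \cite{KM} and \cite[Appendix]{FL}. Hence the right hand side of (\ref{Jdot}) has poles in $x_1$ only at $x_1=-x_j$, and it vanishes at infinity. At these poles the variables $x_1,x_j$ drop out of $S_{\pm1}$. So it also satisfies (\ref{rec}), and (\ref{Jdot}) follows by induction.

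\end{document}
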